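\documentclass[letterpaper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{question}{Question}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bx}{\mathbf x}

\begin{document}

\title[Dyadic Additive Systems]{On Artin's conjecture for dyadic
systems of additive forms}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A conjecture of Artin predicts that $R$ additive forms of degree $k$
in more than $Rk^2$ variables have a common nontrivial $p$-adic zero.
We prove this for $p=2$, for every $R$, and for every degree other
than $2$, $4$ and $8$. In those three degrees we show that $13R/2$,
$21R$ and $72R$ variables suffice. The main difficulty lies in the
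degrees that are powers of two. To reach these from $k=16$ on, we
count solutions with weights that depend upon random roots of unity,
and estimate a fourth moment of the dyadic absolute value of their
Fourier transforms.
\end{abstract}

\maketitle

\section{Introduction}
Artin conjectured that $R$ forms of degree $k$ over $\bQ_p$ have a
common nontrivial zero once the number of variables exceeds $Rk^2$
\cite[Preface]{artin}. For general forms this is false, and the first
counter-example was found over $\bQ_2$ \cite{terjanian}. For a single
additive form it is true \cite{dl:one}, and it has long been expected
to hold for systems of additive forms of equal degree
\cite{dl:many,bg:one}. The dyadic case has been the most resistant,
especially when $k$ is a power of two. We settle that case, for any
number of forms, in all but three degrees.

\subsection{Notation}
Let $\Omega$ be an algebraic closure of $\bQ_2$, with valuation $v$
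normalized by $v(2)=1$ and absolute value $|x|=2^{-v(x)}$. Let
$\mu_n\subset\Omega$ be the group of $n$th roots of unity. Given a
positive integer $k$, write $k=2^\tau k_0$ with $k_0$ odd, and set
$$\gamma=\begin{cases}1&\mbox{for }\tau=0,\\
\tau+2&\mbox{for }\tau>0.\end{cases}$$

A system of $R$ additive forms of degree $k$ in $N$ variables is a map
\begin{equation}\label{system}
f(\bx)=\ba_1x_1^k+\cdots+\ba_Nx_N^k,\qquad
\ba_1,\ldots,\ba_N\in\bQ_2^R.
\end{equation}
We make no assumption on the rank or the minors of the coefficient
matrix. The system is {\em anisotropic} if $\bx=0$ is its only zero in
$\bQ_2^N$. Let $\Delta(R,k)$ be the supremum of those $N$ for which an
anisotropic system exists. In this notation the dyadic case of the
conjecture becomes

\begin{question}
Is $\Delta(R,k)\leq Rk^2$ for all $R$ and $k$?
\end{question}

\subsection{On Earlier Bounds}
For $R=1$ the answer is yes \cite{dl:one}, and Knapp has determined
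$\Delta(1,k)$ exactly \cite{knapp:dyadic}. For $R=2$ it is yes when
$k=2$ \cite{demyanov}, when $k$ is odd \cite{dl:two}, and when $k$ is
even but not of the shape $2^\tau$ or $3\cdot2^\tau$ \cite{bg:two}.
Godinho, Knapp and Rodrigues added $k=6$ \cite{gkr}, and Kr\"anzlein
added $k=2^\tau$ with $\tau\geq16$ \cite{kraenzlein}. Kaesberg, who
completed the case of two forms at odd primes, lists the degrees
$2^\tau$ with $2\leq\tau\leq15$ among those left open for two forms
over $\bQ_2$ \cite[\S1]{kaesberg}.

For general $R$ the classical bounds grow faster than linearly in $R$.
Following Davenport and Lewis \cite{dl:many}, Low, Pitman and Wolff
proved that $O(Rk^3\log(3Rk^2))$ variables suffice \cite{lpw}.
Br\"udern and Godinho obtained $O(R^3k^2)$ \cite{bg:one}, and Knapp
reduced this to $4R^2k^2$ \cite{knapp:systems}. These arguments look
for a nonsingular solution modulo $2^\gamma$ and then lift it. The
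extra growth in $R$ is the price of nonsingularity.

\subsection{Statement of Main Results}

\begin{theorem}\label{main}
Let $R\geq1$ and $k\notin\{2,4,8\}$. Then any $R$ additive forms of
degree $k$ over $\bQ_2$ in more than $Rk^2$ variables have a common
nontrivial zero over $\bQ_2$.
\end{theorem}

We do {\em not} answer Question 1 for $k=2,4,8$. There the conjectured
bounds are $4R$, $16R$ and $64R$, and we prove the following weaker
ones.

\begin{theorem}\label{small}
For every $R\geq1$,
$$\Delta(R,2)<\tfrac{13}{2}R,\qquad \Delta(R,4)<21R,\qquad
\Delta(R,8)<72R.$$
\end{theorem}

In particular $\Delta(R,k)<\frac{13}{8}Rk^2$ without exception. There
is little room in the two smallest degrees. A sum of four squares is
anisotropic, as is a sum of fifteen fourth powers. Taking $R$ copies
in disjoint variables gives $\Delta(R,2)\geq4R$ and
$\Delta(R,4)\geq15R$.

\subsection{The Method and Its Antecedents}
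We never construct a nonsingular solution. Instead we count solutions
modulo a high power of $2$, with weights in $\Omega$. If the system is
anisotropic only $\bx=0$ contributes, so a certain character sum has a
known value. We then choose the weights so that every term of that sum
is dyadically too small.

Two older ideas enter here. Bounding the $p$-adic size of a solution
count term by term, through its expression as a character sum, is the
method of Ax \cite{ax}. Choosing roots of unity $\xi_j$ so that a
product $\prod_j(1-\xi_j\chi(a_j))$ vanishes at every character $\chi$
is the method behind the bound for the Davenport constant due to van
Emde Boas and Kruyswijk \cite{ebk}; see also \cite{meshulam,agp}. Our
weights contain one such factor for each variable and each valuation
that it may take, and we ask only that the product be small. Worst-case
valuations, as in the first idea, give $2Rk^2$ when $k\geq4$ is a
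power of two. Averaging over the roots of unity removes the factor $2$
as soon as $k\geq16$.

\section{Admissible Functions and Moments}

\subsection{Powers and Characters}
From $\bZ_2^*=\{\pm1\}\times(1+4\bZ_2)$ we see that the $k$th powers
of the units of $\bZ_2$ are exactly the elements of $1+2^\gamma\bZ_2$.
We will also use the fact that
\begin{equation}\label{cyclotomic}
v(1-\zeta)=2^{1-n}\quad\mbox{when $\zeta$ has order $2^n$, $n\geq1$.}
\end{equation}

Let $A=\bQ_2/\bZ_2$, and let $A_n=2^{-n}\bZ_2/\bZ_2$ be its subgroup
of order $2^n$. Fix an injective homomorphism $\psi:A\rightarrow
\Omega^*$. The characters of any finite subgroup of $A$ are the maps
$u\mapsto\psi(tu)$ with $t\in\bZ$, and they span the $\Omega$-valued
functions on that subgroup.

Let $m\geq0$. We call a function $F:A\rightarrow\Omega$ {\em
$m$-admissible} if for each $n$ there are a finite set
$X\subset\bZ_2\setminus2^m\bZ_2$ and coefficients $c_x\in\Omega$ with
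\begin{equation}\label{admissible}
F(u)=1+\sum_{x\in X}c_x\psi(x^ku)\quad\mbox{for all }u\in A_n.
\end{equation}
Both $X$ and the $c_x$ may depend upon $n$. It is essential that the
$c_x$ are not required to be integral. The constant function $1$ is
$0$-admissible.

Finally, choose any map $\sigma:A\rightarrow A$ with
$2^\gamma\sigma(w)=w$ for all $w$, and put
$$\varepsilon(u)=\psi\bigl(u-\sigma(2^\gamma u)\bigr).$$
Then $\varepsilon$ takes its values in $\mu_{2^\gamma}$. It is the
product of $\psi(u)$ and a function of $2^\gamma u$, and so
\begin{equation}\label{shift}
\varepsilon(u+t)=\varepsilon(u)\psi(t)\quad\mbox{for }t\in A_\gamma.
\end{equation}

\subsection{Two Basic Lemmas}
The first lemma produces admissible functions.

\begin{lemma}\label{build}
Let $m\geq1$, let $F$ be $(m-1)$-admissible, and let
$G:A\rightarrow\Omega$ be arbitrary. Then
$u\mapsto F(2^ku)+\psi(u)G(2^\gamma u)$ is $m$-admissible.
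\end{lemma}
\begin{proof}
Fix $n$. By (\ref{admissible}), $F(2^ku)=1+\sum c_x\psi((2x)^ku)$ on
$A_n$, where $v(2x)<m$. Expand $G$ in the characters of $2^\gamma
A_n$. This expresses $\psi(u)G(2^\gamma u)$, for $u\in A_n$, as a
linear combination of functions $\psi((1+2^\gamma t)u)$ with
$t\in\bZ$. Each $1+2^\gamma t$ is the $k$th power of a unit.
\end{proof}

The second converts admissible functions that are small on average
into a bound for $\Delta(R,k)$. All our random variables take finitely
many values, so each expectation $\bE$ is a finite average of real
numbers.

\begin{lemma}\label{moment}
Let $\theta>0$ and $0<\rho<1$. Suppose that for every $m\geq1$ there
is a random $m$-admissible function $F_m$ such that
$$\bE\,|F_m(u)|^\theta\leq\rho^m\quad\mbox{for every }u\in A.$$
Then for every $R$,
$$\Delta(R,k)\leq\frac{(1+\theta)kR}{\log_2(1/\rho)}.$$
\end{lemma}
\begin{proof}
Let the system (\ref{system}) be anisotropic. After multiplying by a
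power of $2$, we may assume that every $\ba_j$ lies in $\bZ_2^R$. The
continuous map $f$ has no zero on the compact set
$\bZ_2^N\setminus2\bZ_2^N$. Hence there is an $h\geq1$ such that
$f(\bx)\notin2^h\bZ_2^R$ on that set. Let $m\geq1$ and $n=km+h$. By
homogeneity,
\begin{equation}\label{nosolution}
f(\bx)\notin2^n\bZ_2^R\quad\mbox{for all }
\bx\in\bZ_2^N\setminus2^m\bZ_2^N.
\end{equation}

We claim that any $m$-admissible functions $F^{(1)},\ldots,F^{(N)}$
satisfy
\begin{equation}\label{identity}
\sum_{\lambda\in A_n^R}\;\prod_{j=1}^NF^{(j)}(\lambda\cdot\ba_j)=2^{nR}.
\end{equation}
Each $\lambda\cdot\ba_j$ lies in $A_n$, so we may expand the factors
using (\ref{admissible}). The product becomes
$1+\sum_{\bx}c_{\bx}\psi(\lambda\cdot f(\bx))$, where $\bx$ runs over
a finite subset of $\bZ_2^N\setminus2^m\bZ_2^N$ and the $c_{\bx}$ do
not depend upon $\lambda$. For $\bb\in\bZ_2^R\setminus2^n\bZ_2^R$ the
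character $\lambda\mapsto\psi(\lambda\cdot\bb)$ of $A_n^R$ is
nontrivial, and its values sum to zero. Because of (\ref{nosolution}),
only the constant term survives the sum over $\lambda$. This proves
(\ref{identity}).

By the ultrametric inequality, some term on the left of
(\ref{identity}) has absolute value at least $2^{-nR}$. Consequently
$$2^{-\theta nR}\leq\sum_{\lambda\in A_n^R}\;\prod_{j=1}^N
\bigl|F^{(j)}(\lambda\cdot\ba_j)\bigr|^\theta.$$
Now let $F^{(1)},\ldots,F^{(N)}$ be independent copies of $F_m$, and
take expectations. For each fixed $\lambda$ the $N$ factors are
independent, and each has expectation at most $\rho^m$. Therefore
$2^{-\theta nR}\leq2^{nR}\rho^{mN}$, or equivalently
$$mN\log_2(1/\rho)\leq(1+\theta)(km+h)R.$$
Since $h$ does not depend upon $m$, we may divide by $m$ and let
$m\rightarrow\infty$.
\end{proof}

\begin{remark}
Independence is used only between different variables. Nothing is
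assumed about the joint distribution of the values
$\lambda\cdot\ba_j$. This is why the coefficient matrix needs no
normalization, and why the bound is linear in $R$.
\end{remark}

\section{Degrees Other Than Two}
Throughout this section $k\neq2$. Then $\gamma\leq k$. This is clear
for odd $k$; for $\tau=1$ we have $k\geq6$; and for $\tau\geq2$ we
have $\tau+2\leq2^\tau$.

\subsection{A random admissible product}
For $g\geq1$ and $\theta>0$, define
$$\rho_g(\theta)=2^{-g}\sum_{\zeta\in\mu_{2^g}}|1-\zeta|^\theta.$$
By (\ref{cyclotomic}), $0<\rho_g(\theta)<1$.

\begin{lemma}\label{product}
If $k\neq2$, then for every $\theta>0$,
$$\Delta(R,k)\leq\frac{(1+\theta)kR}{\log_2(1/\rho_\gamma(\theta))}.$$
\end{lemma}
\begin{proof}
Let $\xi_1,\xi_2,\ldots$ be independent and uniformly distributed in
$\mu_{2^\gamma}$. Put $F_0=1$ and
$$F_m(u)=F_{m-1}(2^ku)\bigl(1-\xi_m\varepsilon(u)\bigr).$$
Since $\gamma\leq k$, the value $F_{m-1}(2^ku)$ depends only upon
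$2^\gamma u$. So $-\xi_m\varepsilon(u)F_{m-1}(2^ku)$ has the shape
$\psi(u)G(2^\gamma u)$. By Lemma \ref{build} and induction, $F_m$ is
$m$-admissible.

Fix $u$. The root of unity $\xi_m\varepsilon(u)$ is uniformly
distributed in $\mu_{2^\gamma}$ and independent of $F_{m-1}$. Hence
$$\bE\,|F_m(u)|^\theta=\rho_\gamma(\theta)\,\bE\,|F_{m-1}(2^ku)|^\theta,$$
and by induction this equals $\rho_\gamma(\theta)^m$. Lemma
\ref{moment} applies.
\end{proof}

It remains to choose $\theta$. There are two cases, and only the
second makes use of the averaging.

\subsection{\textbf{Case 1: $k$ is odd, or $k_0\geq3$.}}

\begin{lemma}\label{easy}
If $k\neq2$, then $\Delta(R,k)\leq2^{\gamma-1}kR$. In particular,
$\Delta(R,k)\leq Rk^2$ when $k$ is odd or $k_0\geq3$.
\end{lemma}
\begin{proof}
By (\ref{cyclotomic}), $v(1-\zeta)\geq2^{1-\gamma}$ for all
$\zeta\in\mu_{2^\gamma}$. Thus
$\log_2(1/\rho_\gamma(\theta))\geq2^{1-\gamma}\theta$, and Lemma
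\ref{product} gives $\Delta(R,k)\leq(1+1/\theta)2^{\gamma-1}kR$. Let
$\theta\rightarrow\infty$. If $k$ is odd, then $2^{\gamma-1}=1$. If
$k$ is even and $k_0\geq3$, then $2^{\gamma-1}=2^{\tau+1}<k$.
\end{proof}

\subsection{\textbf{Case 2: $k=2^\tau$ with $\tau\geq2$.}}
Here $2^\gamma=4k$, and Lemma \ref{easy} gives only $2Rk^2$. That
lemma treats every $\zeta\in\mu_{2^\gamma}$ as though it were
primitive, whereas for half of them $v(1-\zeta)$ is at least twice as
large. To profit from this we take $\theta=4$. Write
$\rho_g=\rho_g(4)$. For $c>0$, Lemma \ref{product} now says that
\begin{equation}\label{criterion}
\rho_\gamma^{\,c}<\frac1{32}\quad\mbox{implies}\quad\Delta(R,k)<ckR.
\end{equation}

Half of the elements of $\mu_{2^{g+1}}$ lie in $\mu_{2^g}$, and the
others are primitive. So by (\ref{cyclotomic}),
\begin{equation}\label{recursion}
\rho_1=\frac1{32},\qquad
\rho_{g+1}=\frac12\left(\rho_g+2^{-4/2^g}\right).
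\end{equation}
This gives $\rho_2=9/64$ and $\rho_3=41/128$. Using $2^{-1/2}<0.7072$,
$2^{-1/4}<0.8410$ and $2^{-1/8}<0.9171$, we find in turn that
\begin{equation}\label{values}
\rho_4<0.5138,\qquad\rho_5<0.6774,\qquad\rho_6<0.7973.
\end{equation}

\subsubsection{\textbf{The conjectured bound: $k\geq16$}}

\begin{lemma}\label{large}
If $k=2^\tau$ with $\tau\geq4$, then $\Delta(R,k)<Rk^2$.
\end{lemma}
\begin{proof}
By (\ref{criterion}) it is enough to show that $\rho_\gamma^k<1/32$.
For $k=16$ we have $\gamma=6$, and
$$\rho_6^{16}<(4/5)^{16}<0.0282<1/32.$$

For the larger degrees put $D_g=2^g(1-\rho_g)$. By (\ref{recursion}),
$$D_{g+1}=D_g+2^g\left(1-2^{-4/2^g}\right).$$
Concavity gives $1-2^{-t}\geq t/2$ for $0\leq t\leq1$, and so
$D_{g+1}\geq D_g+2$ for $g\geq2$. Since $D_6>64/5$, it follows that
$D_g>14$ for all $g\geq7$. If $k\geq32$, then $\gamma\geq7$ and
$2^\gamma=4k$. Therefore
$$\rho_\gamma^k=\left(1-\frac{D_\gamma}{4k}\right)^k
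\leq e^{-D_\gamma/4}<e^{-7/2}<\frac1{32},$$
where the last step uses $5\ln2<7/2$.
\end{proof}

\subsubsection{\textbf{Weaker bounds: $k=4$ and $k=8$}}

\begin{lemma}\label{foureight}
We have $\Delta(R,4)<21R$ and $\Delta(R,8)<72R$.
\end{lemma}
\begin{proof}
For $k=4$ we have $\gamma=4$. By (\ref{values}),
$(2\rho_4)^{21}<(1.03)^{21}<2$. Thus $\rho_4^{21}<2^{-20}$, and
(\ref{criterion}) applies with $c=21/4$. For $k=8$ we have $\gamma=5$
and $\rho_5^9<(0.68)^9<0.0311<1/32$. So (\ref{criterion}) applies with
$c=9$.
\end{proof}

\section{Degree Two}
Now let $k=2$, so that $\gamma=3$. The construction of \S3.1 breaks
down, because $F_{m-1}(4u)$ is not a function of $8u$. Indeed, on a
coset $u+A_3$ it takes the two values $F_{m-1}(4u)$ and
$F_{m-1}(4u+\frac12)$. We will select one of these on each coset. The
moments are then governed by a random walk on pairs of values, which
we study first.

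\subsection{A walk on pairs}
For $(a,b)\in\Omega^2$ and $\zeta\in\mu_8$, define
$$T_\zeta(a,b)=\begin{cases}
(a-\zeta a,\;a+\zeta a)&\mbox{for }\zeta\in\mu_4,\\
(a-\zeta b,\;a+\zeta b)&\mbox{for }\zeta\notin\mu_4.
\end{cases}$$
Call $(a,b)$ {\em balanced} if $|a-b|\leq2^{-1/2}|a|$. This includes
the pair $(0,0)$, and it forces $|a|=|b|$. Call $(a,b)$ {\em
degenerate} if exactly one entry is zero. No pair is of both kinds.
Let $\mathcal P$ be the set of pairs that are balanced or degenerate,
and on $\mathcal P$ define
$$\Phi(a,b)=\begin{cases}
|a|^4&\mbox{for }(a,b)\mbox{ balanced},\\
\frac74\max\{|a|,|b|\}^4&\mbox{for }(a,b)\mbox{ degenerate}.
\end{cases}$$

\begin{lemma}\label{walk}
If $(a,b)\in\mathcal P$, then $T_\zeta(a,b)\in\mathcal P$ for every
$\zeta\in\mu_8$, and
$$\frac18\sum_{\zeta\in\mu_8}\Phi(T_\zeta(a,b))\leq
\frac{87}{256}\,\Phi(a,b).$$
\end{lemma}
\begin{proof}
For $\zeta=\pm1$ the new pair is $(0,2a)$ or $(2a,0)$. It lies in
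$\mathcal P$, and $\Phi=\frac7{64}|a|^4$. For $\zeta$ of order $4$ its
entries have absolute value $2^{-1/2}|a|$, while their difference has
absolute value $|a|/2$. So it is balanced, and $\Phi=\frac14|a|^4$.
Together the four elements of $\mu_4$ contribute $\frac{23}{32}|a|^4$
to the sum.

Let $\zeta$ have order $8$, and suppose first that $(a,b)$ is
balanced. From $a-\zeta b=(1-\zeta)a+\zeta(a-b)$ and
$|1-\zeta|=2^{-1/4}$ we get $|a-\zeta b|=2^{-1/4}|a|$. The difference
of the two new entries has absolute value $|2b|=|a|/2$. So the new
pair is balanced, with $\Phi=\frac12|a|^4$. The average over $\mu_8$
is therefore
$$\frac18\left(\frac{23}{32}+2\right)|a|^4=\frac{87}{256}\,\Phi(a,b).$$

Suppose instead that $(a,b)$ is degenerate, and let
$M=\max\{|a|,|b|\}$. For $\zeta$ of order $8$ the new pair is $(a,a)$
or $(-\zeta b,\zeta b)$. Either one is balanced, with $\Phi=M^4$. So
the average is at most
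$$\frac18\left(\frac{23}{32}+4\right)M^4=\frac{151}{256}M^4
<\frac{87}{256}\cdot\frac74M^4,$$
as required.
\end{proof}

\subsection{The bound for quadratic forms}

\begin{lemma}\label{two}
We have $\Delta(R,2)<13R/2$.
\end{lemma}
\begin{proof}
Let $\xi_1,\xi_2,\ldots$ be independent and uniformly distributed in
$\mu_8$. Put $F_0=1$, and suppose that $F_{m-1}$ has been defined in
terms of $\xi_1,\ldots,\xi_{m-1}$. By (\ref{shift}), each coset
$u+A_3$ contains exactly one point $u^*$ with
$\xi_m\varepsilon(u^*)=1$, and then
$\psi(u-u^*)=\xi_m\varepsilon(u)$. Define
$$F_m(u)=F_{m-1}(4u)-\psi(u-u^*)F_{m-1}(4u^*).$$
For given $\xi_m$, the point $u^*$ depends only upon $8u$. So by Lemma
\ref{build} and induction, $F_m$ is $m$-admissible.

Let $P_m(u)=\bigl(F_m(u),F_m(u+\frac12)\bigr)$ and
$\zeta=\xi_m\varepsilon(u)$. Since $\psi(4u-4u^*)=\zeta^4$, we have
$4u^*=4u$ when $\zeta\in\mu_4$, and $4u^*=4u+\frac12$ otherwise.
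Replacing $u$ by $u+\frac12$ leaves $4u$ and $u^*$ unchanged, and
changes the sign of $\psi(u-u^*)$. Hence
$$P_m(u)=T_\zeta\bigl(P_{m-1}(4u)\bigr).$$
For fixed $u$, the root of unity $\zeta$ is uniformly distributed in
$\mu_8$ and independent of $P_{m-1}(4u)$. The pair $P_0(u)=(1,1)$ is
balanced, with $\Phi=1$. By Lemma \ref{walk} and induction,
$P_m(u)\in\mathcal P$ and
$$\bE\,|F_m(u)|^4\leq\bE\,\Phi(P_m(u))\leq(87/256)^m.$$
Lemma \ref{moment}, with $\theta=4$, gives
$\Delta(R,2)\leq10R/\log_2(256/87)$. Finally
$$(87/256)^{13}<(0.34)^{13}<9\cdot10^{-7}<2^{-20},$$
so that $\log_2(256/87)>20/13$.
\end{proof}

\section{Proof of Main Results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k\notin\{2,4,8\}$. If $k$ is odd or $k_0\geq3$, then
$\Delta(R,k)\leq Rk^2$ by Lemma \ref{easy}. Otherwise $k=2^\tau$ with
$\tau\geq4$, and the same bound holds by Lemma \ref{large}. Thus no
system in more than $Rk^2$ variables is anisotropic.
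\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Combine Lemmas \ref{foureight} and \ref{two}.
\end{proof}

\end{document}
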